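\documentclass{amsart}
\usepackage{amssymb,amsthm,geometry,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{trace}
\DeclareMathOperator{\Prob}{Prob}
\newcommand{\g}{\mathfrak g}
\newcommand{\kf}{\mathfrak k}
\newcommand{\p}{\mathfrak p}
\newcommand{\af}{\mathfrak a}
\newcommand{\Nc}{\mathcal N}

\begin{document}

\title{On the spectrum of orbifold quotients of rank one symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Weyl's law and the limit multiplicity theorem both say that the spectrum of a compact locally symmetric space, divided by the volume, resembles the spectrum of the universal cover. The first concerns high frequencies, and the second concerns sequences that converge in the sense of Benjamini and Schramm. In its usual form each depends on a lower bound for the injectivity radius. For hyperbolic surfaces and $3$-manifolds this hypothesis cannot be dropped.

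This article removes it for all compact orbifolds $M$, arithmetic or not, modeled on a rank one symmetric space of dimension $n\geq4$. Benjamini--Schramm convergence is shown to be equivalent to Plancherel convergence. The number of Laplace eigenvalues up to $\lambda^2$ is shown to be $c_n\Vol(M)\lambda^n+O(\Vol(M)\lambda^{n-1})$, with an implied constant that depends only on the symmetric space. In the absence of mirrors the remainder improves by a factor $\log\lambda$. The proof adapts the combination of Zassenhaus neighborhoods, restricted roots and volume comparison used by Adeboye, Wang and Wei.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a symmetric space of non-compact type and dimension $n$, and let $G$ be its isometry group. A discrete subgroup $\Gamma<G$ is a \emph{cocompact lattice} if the orbifold $M=\Gamma\backslash X$ is compact. Write $V$ for the volume of $M$, and $\Nc(\lambda)$ for the number of eigenvalues of its Laplacian in $[0,\lambda^2]$. \emph{Weyl's law} is the asymptotic formula $\Nc(\lambda)\sim c_nV\lambda^n$, where $(2\pi)^nc_n$ is the volume of the Euclidean unit ball.

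For $x\in X$ and $R>0$ put
\[N_R(x)=\#\{\gamma\in\Gamma: d(x,\gamma x)\leq R\}.\]
The \emph{$R$-thin part} of $M$ is the set where $N_R>1$. Let $\omega(R)$ be its volume divided by $V$. A sequence of cocompact lattices $\Gamma_i$ is \emph{Benjamini--Schramm convergent} if $\omega_i(R)\to0$ for every $R$. Normalize Haar measure so that $\Vol(\Gamma\backslash G)=V$, and let $\pi_\Gamma$ be the regular representation on $L^2(\Gamma\backslash G)$. The sequence is \emph{Plancherel convergent} if
\[\frac1{V_i}\tr\pi_{\Gamma_i}(f)\longrightarrow f(e)\qquad\text{for all } f\in C_c^\infty(G).\]
This says that the multiplicities of the irreducible representations, divided by the volume and tested against $f$, approach the Plancherel measure of $G$.

Ab\'ert, Bergeron, Biringer, Gelander, Nikolov, Raimbault and Samet \cite{7s} deduced the second kind of convergence from the first for \emph{uniformly discrete} sequences. These are the sequences for which one neighborhood of the identity meets all conjugates of all the $\Gamma_i$ trivially. Gavelli and Kamp \cite{GK} showed that the implication fails in general for surfaces. For arithmetic lattices, number theory can take the place of uniform discreteness \cite{Fra,FHR1}. This leaves the question for the rank one spaces, which carry the non-arithmetic lattices. Uniform discreteness does fail there, since closed hyperbolic manifolds of every dimension can have arbitrarily short geodesics \cite{BT}. The same difficulty affects the remainder in Weyl's law. Section~\ref{history} surveys the earlier results.

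Theorem~\ref{MainThm} treats both problems with one inequality, valid for every cocompact lattice when $X$ has rank one and $n\geq4$. It implies that the two kinds of convergence coincide (Corollary~\ref{equiv}). It also gives
\[|\Nc(\lambda)-c_nV\lambda^n|\leq C\,V\,\frac{\lambda^{n-1}}{\log\lambda}\qquad(\lambda\geq2),\]
with $C$ depending only on $X$, provided that $\Gamma$ contains no reflections (Corollary~\ref{Weyl}). This is the remainder that B\'erard \cite{Ber} obtained for one manifold at a time. Both conclusions are false for $n=2$ and $n=3$, so the range of dimensions is sharp. We do not compute $C$, and we do not treat orbifolds with cusps or spaces of higher rank.

The method comes from the volume bounds of Adeboye, Wang and Wei \cite{AWW}, which build on \cite{AW}. They work in the group, where H. C. Wang's Zassenhaus neighborhood \cite{Wang69} handles elements of finite and infinite order alike. They read Wang's constants off the roots, and turn them into a volume by Gunther's comparison theorem. Their argument takes place at one well chosen point of $M$. Here it is carried out at every point. Wang's constant $C_1$, the largest eigenvalue of $\ad H$ for a unit vector $H$, is replaced by a sum $\sigma$ of several of the largest eigenvalues. This sum bounds the rate at which short elements of $\Gamma$ can accumulate. It is smaller than the rate $h$ of volume growth exactly when $n\geq4$, and it follows that $N_R$ is bounded in $L^s$ for some $s>1$, uniformly in $\Gamma$ (Theorem~\ref{moment}). The passage from the local comparison to the integral bound uses a contraction inequality of the kind introduced by Eskin, Margulis and Mozes \cite{EMM}.

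\section{Symmetric Spaces}\label{Sec:SS}

From now on $X$ has rank one, and its metric is scaled so that the largest sectional curvature is $-1$. The lattice $\Gamma$ is always cocompact and may have torsion. Except where stated, $n\geq4$. The letter $C$ denotes positive constants that depend only on $X$, and on an exponent $s$ once it has been fixed. Their values may change from line to line.

Let $\g$ be the Lie algebra of $G$ and $B$ its Killing form. A point $x\in X$ determines a Cartan involution $\theta_x$ and a decomposition $\g=\kf_x\oplus\p_x$. Let $\langle\xi,\zeta\rangle_x$ be the positive multiple of $-B(\xi,\theta_x\zeta)$ for which $\p_x\simeq T_xX$ is an isometry. If $H\in\p_x$ is a unit vector and $y=\exp(tH)x$, then
\begin{equation}\label{norm}
\|\xi\|_y=\|e^{-t\ad H}\xi\|_x .
\end{equation}
The operator $\ad H$ is self-adjoint, and its eigenvalues lie in $\{0,\pm1,\pm2\}$. Let $m_1$ and $m_2$ be the multiplicities of $1$ and $2$, so that $m_1+m_2=n-1$. By (\ref{norm}), the function $y\mapsto\|\xi\|_y^2$ is convex along geodesics, and
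\begin{equation}\label{lip}
\|\xi\|_y\leq e^{2d(x,y)}\|\xi\|_x .
\end{equation}
The volume density of $X$ in polar coordinates is
\[D(r)=(\sinh r)^{m_1}(\tfrac12\sinh 2r)^{m_2}.\]

Triangles in $X$ are uniformly thin \cite[III.H.1]{BH}. We use this in the following form. There is a constant $\delta_0$ such that, for any $x,y,o\in X$ and
\[t=(y|o)_x=\tfrac12\big(d(x,y)+d(x,o)-d(y,o)\big),\]
the points of $[x,y]$ and $[x,o]$ at any common distance $t'\leq t$ from $x$ are within $\delta_0$ of each other. Moreover, the point of $[x,o]$ at distance $t$ from $x$ is within $\delta_0$ of $[o,y]$.

Put $h=m_1+2m_2$, and let $\Delta\geq0$ be the Laplacian. For $\tau\geq h/2$ let $\varphi_\tau(r)$ be the radial eigenfunction with eigenvalue $\tau^2$ and $\varphi_\tau(0)=1$. It satisfies $|\varphi_\tau|\leq1$. By spherical inversion \cite[Ch. IV]{Hel}, there is a measure $m$ on $[h/2,\infty)$ such that, for an even Schwartz function $f$, the operator $f(\sqrt\Delta)$ on $X$ has the radial kernel
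\begin{equation}\label{kernel}
k_f(r)=\int f(\tau)\varphi_\tau(r)\,dm(\tau).
\end{equation}
Harish-Chandra's formula for the $c$-function, with Stirling's formula, shows that $m$ has a continuous density equal to $nc_n\tau^{n-1}(1+O(\tau^{-2}))$. Writing $m(\lambda)=m([0,\lambda])$, we have
\begin{equation}\label{planch}
dm(\tau)\leq C\tau^{n-1}d\tau,\qquad m(\lambda)=c_n\lambda^n+O(\lambda^{n-2})\quad(\lambda\geq1).
\end{equation}

The next estimate is standard. We include the proof because the dependence on $r$ matters.

\begin{lemma}\label{spherical}
For $\tau\geq h/2$ and $r\geq0$, we have $|\varphi_\tau(r)|\leq Ce^{Cr}(1+\tau r)^{-3/2}$.
\end{lemma}

\begin{proof}
Note that $\tau>1$. We may assume $r\geq1/\tau$. The function $u=D^{1/2}\varphi_\tau$ satisfies $u''+(\tau^2-q)u=0$, where $q=(D^{1/2})''/D^{1/2}$ and $|q|\leq C(1+r^{-2})$. Hence $E=\tau^2u^2+(u')^2$ satisfies $|E'|\leq|q|E/\tau$.

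From $(D\varphi_\tau')'=-\tau^2D\varphi_\tau$ we get $|\varphi_\tau'(r)|\leq\tau^2r$, and so $E(1/\tau)\leq C\tau^{3-n}$. Since $\int_{1/\tau}^r|q|/\tau\leq C(1+r)$, it follows that $u(r)^2\leq Ce^{Cr}\tau^{1-n}$. Finally $D(r)\geq r^{n-1}$ and $(n-1)/2\geq3/2$.
\end{proof}

\section{The Constants $h$ and $\sigma$}\label{Sec:Cs}

Let $\mu_1\geq\mu_2\geq\cdots$ be the eigenvalues of $\ad H$, repeated according to multiplicity. Let $\ell$ be the rank of the complex Lie algebra $\g\otimes\mathbb C$. The constant $h$ is the sum of all the positive $\mu_j$. We define
\[\sigma=\mu_1+\cdots+\mu_\ell .\]
In our normalization, Wang's constant $C_1$ is the single term $\mu_1$. This section shows that $\sigma$ controls the number of short elements of $\Gamma$ as the base point moves, while $h$ controls the proportion of directions in which that number can grow.

\begin{theorem}[Zassenhaus, Kazhdan--Margulis, Wang; see \cite{KM}, \cite{Wang69}, {\cite[Theorem 8.16]{Rag}}]\label{Zass}
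There is $\varepsilon_0>0$ with the following property. For every discrete subgroup $\Gamma<G$ and every $x\in X$, the elements $\exp\xi\in\Gamma$ with $\|\xi\|_x\leq\varepsilon_0$ lie in a connected nilpotent Lie subgroup of $G$.
\end{theorem}

We decrease $\varepsilon_0$ so that $\ad\xi$ is the principal logarithm of $\Ad(\exp\xi)$ whenever $\|\xi\|_x\leq\varepsilon_0$. In particular, $\exp$ is injective on this ball. Let $L_x$ be the additive group generated by the vectors $\xi$ with $\|\xi\|_x\leq\varepsilon_0$ and $\exp\xi\in\Gamma$. Let $\af_x$ be its real span.

\begin{lemma}\label{lattice}
The space $\af_x$ is an abelian subalgebra of dimension at most $\ell$. The group $L_x$ is discrete, and $\exp L_x\subset\Gamma$. There is a point $o\in X$ such that, for every $\xi\in\af_x$, the function $y\mapsto\|\xi\|_y$ is non-decreasing along every geodesic ray from $o$.
\end{lemma}

\begin{proof}
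Every element of a cocompact lattice is semisimple. The Zariski closure of a connected nilpotent linear group is connected and nilpotent, so its semisimple elements are central. By Theorem~\ref{Zass}, the operators $\Ad(\exp\xi)$ coming from the generators of $L_x$ therefore commute. Each $\ad\xi$ is a polynomial in $\Ad(\exp\xi)$. Thus the generators are commuting semisimple elements of $\g$, and $\af_x$ lies in a Cartan subalgebra. This gives the bound on the dimension and the inclusion $\exp L_x\subset\Gamma$. Discreteness of $L_x$ follows, because $\exp$ is injective near $0$.

Every Cartan subalgebra is stable under $\theta_o$ for some $o$ \cite[Proposition 6.59]{Kna}. Then $[\xi,\theta_o\xi]=0$ for $\xi\in\af_x$. By (\ref{norm}), the derivative of $\|\xi\|_y^2$ at $o$ in a direction $H\in\p_o$ is a multiple of
\[B([H,\xi],\theta_o\xi)=B(H,[\xi,\theta_o\xi])=0.\]
A convex function is non-decreasing along the rays from a critical point.
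\end{proof}

Let $\rho>0$ and put $\varepsilon=\varepsilon_0e^{-2\rho}$. Define the $\Gamma$-invariant function
\[\nu(y)=\#\{\xi\in\g:\|\xi\|_y\leq\varepsilon,\ \exp\xi\in\Gamma\}.\]
Fix $x$, and choose $o$ as in Lemma~\ref{lattice}. For $y\in X$ write
\[E_y=\{\xi\in\af_x:\|\xi\|_y\leq\varepsilon\},\qquad t(y)=(y|o)_x .\]
By (\ref{lip}), we have $\nu(y)=\#(L_x\cap E_y)$ whenever $d(x,y)\leq\rho$. The difference of two points in a translate of $\frac12E_x$ lies in $E_x$. Hence we have the following.

\begin{remark}\label{cover}
A subset of $\af_x$ that is covered by $k$ translates of $\frac12E_x$ contains at most $k\,\nu(x)$ points of $L_x$.
\end{remark}

In the next two propositions the constants do not depend on $\rho$.

\begin{prop}\label{growth}
If $d(x,y)\leq\rho$, then
\[E_y\subset e^{2\delta_0+2t(y)}E_x\qquad\text{and}\qquad\nu(y)\leq Ce^{\sigma t(y)}\nu(x).\]
\end{prop}

\begin{proof}
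Let $t=t(y)$, and let $w$ be the point of $[x,o]$ at distance $t$ from $x$. Choose $z\in[o,y]$ within $\delta_0$ of $w$. By Lemma~\ref{lattice} and (\ref{lip}),
\[\|\xi\|_y\geq\|\xi\|_z\geq e^{-2\delta_0}\|\xi\|_w\qquad(\xi\in\af_x).\]
So $E_y\subset e^{2\delta_0}E_w$. The first claim now follows from (\ref{lip}).

By (\ref{norm}), the eigenvalues of the form $\|\cdot\|_w^2$ on $\g$, relative to $\|\cdot\|_x^2$, are $e^{-2\mu_1t}\leq e^{-2\mu_2t}\leq\cdots$. By the min-max principle, the $j$th smallest eigenvalue of its restriction to $\af_x$ is at least $e^{-2\mu_jt}$. Thus the $j$th longest semi-axis of the ellipsoid $E_w$ is at most $\varepsilon e^{\mu_jt}$. There are at most $\ell$ axes, and $\mu_j\geq0$ for $j\leq\ell$. Therefore $e^{2\delta_0}E_w$ is covered by $Ce^{\sigma t}$ translates of $\frac12E_x$, and Remark~\ref{cover} applies.
\end{proof}

Now let $y=\exp(\rho H)x$, where $H$ is uniformly distributed on the unit sphere of $\p_x$. The symbols $\Prob$ and $\mathbb E$ refer to this distribution.

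\begin{prop}\label{shadow}
For all $t\geq0$, we have $\Prob\big(t(y)\geq t\big)\leq Ce^{-ht}$.
\end{prop}

\begin{proof}
The event is empty if $t>d(x,o)$. Otherwise let $w$ be the point of $[x,o]$ at distance $t$ from $x$. If $t(y)\geq t$, then $\exp(tH)x$ is within $\delta_0$ of $w$. So the segment $\{\exp(uH)x:t\leq u\leq t+1\}$ lies in the ball of radius $\delta_0+1$ about $w$. Comparing volumes in polar coordinates about $x$ gives
\[\Prob\big(t(y)\geq t\big)\int_t^{t+1}D(u)\,du\leq C.\]
The integral is at least $e^{ht}/C$.
\end{proof}

\section{Determination of the Constants $h$ and $\sigma$}\label{Sec:Determine}

Both constants are determined by the restricted root multiplicities and the rank of the complexification. In every case $\ell\leq n-1$, so the $\ell$ largest eigenvalues of $\ad H$ are positive. They consist of $\min(\ell,m_2)$ twos followed by ones. Hence
\[\sigma=\ell+\min(\ell,m_2).\]
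The classification of the rank one spaces gives the following table, in which $k\geq2$.
\[
\begin{array}{l|c|c|c|c|c|c}
X&\g&m_1&m_2&\ell&h&\sigma\\ \hline
\mathbf H^n&\mathfrak{so}(n,1)&n-1&0&\lfloor\frac{n+1}2\rfloor&n-1&\lfloor\frac{n+1}2\rfloor\\[2pt]
\mathbb C\mathbf H^k&\mathfrak{su}(k,1)&2k-2&1&k&2k&k+1\\[2pt]
\mathbb H\mathbf H^k&\mathfrak{sp}(k,1)&4k-4&3&k+1&4k+2&k+4\\[2pt]
\mathbb O\mathbf H^2&\mathfrak f_{4(-20)}&8&7&4&22&8
\end{array}
\]

\begin{prop}\label{table}
If $X$ has rank one and dimension at least $4$, then $\sigma<h$. For $\mathbf H^2$ and $\mathbf H^3$ the two constants are equal.
\end{prop}

For the rest of the article we fix an exponent $s$ with $1<s<h/\sigma$, and we put $\delta=1-1/s$.

\section{The Number of Short Elements}\label{Sec:Short}

Propositions~\ref{growth} and~\ref{shadow} show that the mean of $\nu^s$ over a sphere is at most a constant times its value at the center. To make the constant smaller than $1$, we use the fact that a given vector is stretched in most directions.

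\begin{lemma}\label{stretch}
For every $A>0$, the probability that $\|\xi\|_y<A\|\xi\|_x$ tends to $0$ as $\rho\to\infty$, uniformly in $x\in X$ and $\xi\in\g\setminus\{0\}$.
\end{lemma}

\begin{proof}
By homogeneity we may fix $x$ and assume $\|\xi\|_x=1$. Let $Q_H$ be the orthogonal projection onto the sum of the negative eigenspaces of $\ad H$. By (\ref{norm}), $\|\xi\|_y\geq e^{\rho}\|Q_H\xi\|_x$.

The eigenvalues of $\ad H$ do not depend on the unit vector $H$, so $H\mapsto Q_H\xi$ is a polynomial map on the unit sphere. Suppose that it vanished identically. Then $Q_H\xi=Q_{-H}\xi=0$, and hence $[H,\xi]=0$, for every $H\in\p_x$. As $\p_x$ generates $\g$, the vector $\xi$ would be central, which is impossible. So the zero set has measure zero.

The functions $\xi\mapsto\Prob(\|Q_H\xi\|_x\leq\eta)$ on the unit sphere of $\g$ are upper semicontinuous, and they decrease to $0$ as $\eta\to0$. By Dini's theorem the convergence is uniform.
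\end{proof}

\begin{prop}\label{contract}
There is $\rho>0$, depending only on $X$ and $s$, such that for every $\Gamma$ and every $x\in X$,
\[\mathbb E\,\nu(y)^s\leq\tfrac12\nu(x)^s+C .\]
\end{prop}

\begin{proof}
By Propositions~\ref{growth} and~\ref{shadow}, for every integer $t_0\geq0$,
\begin{equation}\label{tail}
\mathbb E\big[\nu(y)^s;\ t(y)\geq t_0\big]\leq C\,\nu(x)^s\sum_{j\geq t_0}e^{(s\sigma-h)j}.
\end{equation}
The series converges, and $C$ is independent of $\rho$. We choose four constants in the following order.
\begin{enumerate}[(a)]
\item Choose $t_0$ so that the right side of (\ref{tail}) is at most $\frac18\nu(x)^s$. Put $b=e^{2\delta_0+2t_0}$.
\item By Remark~\ref{cover}, choose $b'$, depending only on $b$ and $\ell$, so that $\#\big(L_x\cap(b+3)E_x\big)\leq b'\nu(x)$.
\item Choose a positive integer $A$ with $(b'/A)^s\leq\frac18$.
\item Choose $\rho$ so that the probability in Lemma~\ref{stretch} is at most $\frac18(b')^{-s}$.
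\end{enumerate}

Suppose first that every non-zero vector of $L_x$ has $\|\xi\|_x>\varepsilon/A$. Then $\nu(x)\leq(2A+1)^\ell$, and (\ref{tail}) with $t_0=0$ gives $\mathbb E\,\nu(y)^s\leq C$.

Otherwise fix a non-zero $\xi\in L_x$ with $\|\xi\|_x\leq\varepsilon/A$. The points $y$ with $t(y)\geq t_0$ contribute at most $\frac18\nu(x)^s$ to the mean. For all other $y$, Proposition~\ref{growth} gives $E_y\subset bE_x$, and so $\nu(y)\leq b'\nu(x)$. By (d), those among them with $\|\xi\|_y<A\|\xi\|_x$ contribute at most $\frac18\nu(x)^s$.

It remains to consider $y$ with $E_y\subset bE_x$ and $\|\xi\|_y\geq A\|\xi\|_x$. Let $q$ be the least positive integer with $q\|\xi\|_y>2\varepsilon$. Then $(q-1)\|\xi\|_x\leq2\varepsilon/A$, so that $\|q\xi\|_x\leq3\varepsilon/A$. The sets
\[(L_x\cap E_y)+jq\xi,\qquad 0\leq j<A,\]
are pairwise disjoint, because $\|q\xi\|_y>2\varepsilon$. They all lie in $L_x\cap(b+3)E_x$. Hence $A\,\nu(y)\leq b'\nu(x)$, and by (c) these points also contribute at most $\frac18\nu(x)^s$.
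\end{proof}

The quantity that enters the trace formula is
\[P(R)=\int_M\big(N_R(x)-1\big)\,dx .\]

\begin{theorem}\label{moment}
Let $X$ have rank one and dimension at least $4$, and let $1<s<h/\sigma$. For every cocompact lattice $\Gamma$ and every $R>0$,
\[\int_MN_R(x)^s\,dx\leq Ce^{shR}\,V\qquad\text{and}\qquad P(R)\leq Ce^{hR}\,\omega(R)^\delta\,V .\]
\end{theorem}

\begin{proof}
Take $\rho$ from Proposition~\ref{contract}. The function $\nu$ is bounded, since $M$ is compact. Haar measure on $\Gamma\backslash G$ is invariant under right translation, so taking spherical means preserves integrals over $M$. Integrating the proposition gives
\[\int_M\nu^s\leq\tfrac12\int_M\nu^s+CV,\]
and so $\int_M\nu^s\leq CV$.

Given $x$, choose a neighborhood $U$ of $e$ with $U^{-1}U\subset\exp\{\xi:\|\xi\|_x\leq\varepsilon\}$. By volume packing in $G$, the set $\{g:d(x,gx)\leq R\}$ is covered by $Ce^{hR}$ left translates of $U$. By homogeneity the constant does not depend on $x$. Each translate contains at most $\nu(x)$ elements of $\Gamma$. Therefore $N_R\leq Ce^{hR}\nu$, which proves the first inequality.

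The function $N_R-1$ is supported on a set of volume $\omega(R)V$. The second inequality thus follows from H\"older's inequality.
\end{proof}

\begin{remark}
Let $x\in X$. On the unit ball about $x$ we have $N_4\geq N_2(x)$, and the image of this ball in $M$ has volume at least $1/(CN_2(x))$. So Theorem~\ref{moment} gives $N_2(x)^{s-1}\leq CV$. In particular it contains, without the numerical values, the lower bound for $V$ that is the subject of \cite{AWW}.
\end{remark}

\section{The Volume of Displacement Tubes}\label{Sec:Tubes}

Theorem~\ref{moment} bounds $P(1)$. At high frequency we also need to know how fast $P(r)$ decreases as $r\to0$. This follows from Gunther's theorem in its version for tubes.

\begin{theorem}[see \cite{EH}, {\cite[Ch. 8]{Gray}}]\label{Gun}
Let $F$ be a complete totally geodesic submanifold of dimension $k<n$ in a simply connected complete $n$-manifold with sectional curvature at most $-1$. Let $J(t)$ be the volume density, in polar coordinates about $F$, along a normal geodesic ray. Then
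\[\frac{J(t)}{\cosh^kt\,\sinh^{n-1-k}t}\]
is a non-decreasing function of $t>0$.
\end{theorem}

A \emph{reflection} is an isometry whose fixed set is a hypersurface. Put $\kappa=1$ if $\Gamma$ contains a reflection, and $\kappa=5/4$ if it does not.

\begin{prop}\label{scaling}
For $0<r\leq1$, we have $P(r)\leq Cr^\kappa P(1)$.
\end{prop}

\begin{proof}
We may assume $r\leq\frac12$. Write $d_\gamma(x)=d(x,\gamma x)$, and let $Z_\gamma$ be the centralizer of $\gamma$ in $\Gamma$. Unfolding the integral gives
\[P(r)=\sum_{[\gamma]\neq e}\Vol\big(Z_\gamma\backslash\{d_\gamma\leq r\}\big),\]
where the sum is over conjugacy classes. Fix $\gamma\neq e$, and let $F$ be the set where $d_\gamma$ is smallest. It is the fixed set or the axis of $\gamma$, and so is totally geodesic of some dimension $k<n$. If $\gamma$ is not a reflection, then $k\leq n-2$. The group $Z_\gamma$ preserves $F$ and permutes its normal rays. It therefore suffices to compare volumes along one unit speed normal ray $c$.

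The function $f(t)=d_\gamma(c(t))$ is convex and non-decreasing. Suppose that $t_0>0$ and $f(t_0)\leq r$. We claim that
\begin{equation}\label{diverge}
f(t)\leq2r\,\frac{\sinh2t}{\sinh2t_0}\qquad(t\geq t_0).
\end{equation}
Let $\alpha,\beta:[0,1]\to X$ be the geodesics from $c(0)$ to $\gamma c(0)$ and from $c(t_0)$ to $\gamma c(t_0)$. Their speeds are at most $r$. Let $c_u$ be the geodesic with $c_u(0)=\alpha(u)$ and $c_u(t_0)=\beta(u)$. Then $c_0=c$ and $c_1=\gamma c$. By convexity of the distance function, each $c_u$ has speed at most $1$.

The curvature operator along $c_u$ is parallel. So, in a suitable parallel orthonormal frame, each component $v$ of the Jacobi field $Y=\partial_uc_u$ solves $v''=a^2v$ for a constant $a\in[0,2]$. Thus
\[v(t)=\frac{v(t_0)\sinh at-v(0)\sinh a(t-t_0)}{\sinh at_0},\]
read as a limit when $a=0$. For $t\geq t_0$ the ratio $\sinh at/\sinh at_0$ is non-decreasing in $a$. Hence
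\[|Y(t)|\leq\big(|Y(0)|+|Y(t_0)|\big)\frac{\sinh2t}{\sinh2t_0},\]
and integrating over $u$ proves (\ref{diverge}).

Define $t_1\geq t_0$ by $\sinh2t_1=\sinh(2t_0)/(2r)$. By (\ref{diverge}), $f\leq1$ on $[0,t_1]$. Put
\[A(t)=\int_0^tJ,\qquad A_0(t)=\int_0^t\cosh^ku\,\sinh^{n-1-k}u\,du .\]
By Theorem~\ref{Gun}, the ratio $A/A_0$ is non-decreasing. The function $A_0$ is comparable to $t^{n-k}$ for $t\leq1$, and to $e^{(n-1)t}$ for $t\geq1$. Since $\kappa\leq n-k$ and $2\kappa\leq n-1$, the function $A_0(t)/(\sinh2t)^\kappa$ is non-decreasing up to a bounded factor. Therefore
\[\frac{A(t_0)}{A(t_1)}\leq\frac{A_0(t_0)}{A_0(t_1)}\leq C\left(\frac{\sinh2t_0}{\sinh2t_1}\right)^{\kappa}\leq Cr^\kappa .\]
So along every normal ray, the measure of $\{d_\gamma\leq r\}$ is at most $Cr^\kappa$ times that of $\{d_\gamma\leq1\}$. Now integrate over the rays modulo $Z_\gamma$, and sum over $[\gamma]$.
\end{proof}

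\section{Orbifold Spectral Bounds}\label{Sec:Spec}

The estimates of the last two sections bound everything in the trace formula apart from the term of the identity. We record the result as one theorem and then draw its consequences. Fix a base point $x_0\in X$.

\begin{theorem}\label{MainThm}
Let $X$ be a rank one symmetric space of non-compact type and dimension $n\geq4$, and let $0<\delta<1-\sigma/h$. There is a constant $C$, depending only on $X$ and $\delta$, such that the following hold for every cocompact lattice $\Gamma$ of $G$.
\begin{enumerate}[(i)]
\item If $f\in C_c^\infty(G)$ is supported in $\{g:d(x_0,gx_0)\leq R\}$, then
\[\left|\frac{\tr\pi_\Gamma(f)}{V}-f(e)\right|\leq Ce^{hR}\,\|f\|_\infty\,\omega(R)^\delta .\]
\item For all $\lambda\geq1$ and $T\geq1$,
\[\left|\frac{\Nc(\lambda)}{V}-m(\lambda)\right|\leq C\,\frac{\lambda^{n-1}}{T}+Ce^{CT}\lambda^{n-\kappa}\,\omega(T)^\delta,\]
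where $\kappa=1$ if $\Gamma$ contains a reflection and $\kappa=5/4$ otherwise.
\end{enumerate}
\end{theorem}

\begin{proof}
We have
\[\tr\pi_\Gamma(f)=\int_{\Gamma\backslash G}\sum_{\gamma\in\Gamma}f(g^{-1}\gamma g)\,dg.\]
The identity contributes $Vf(e)$. The other terms contribute at most $\|f\|_\infty P(R)$ in absolute value. So (i) follows from Theorem~\ref{moment}, with $s=1/(1-\delta)$.

For (ii) we first construct test functions. Let $\chi\geq0$ be an even Schwartz function with integral $1$ whose Fourier transform is supported in $[-1,1]$. Put $\Phi(u)=\int_{|u|}^\infty\chi$. Let $\psi$ be the convolution of $\chi$ with $u\mapsto\Phi(\max(|u|-1,0))$, divided by $\int_{-1}^1\chi$. Then $\psi$ is an even Schwartz function, its Fourier transform is supported in $[-1,1]$, and $\psi\geq\Phi$. Define
\[f_\pm(\tau)=\int_{-\lambda}^{\lambda}T\chi\big(T(\tau-u)\big)\,du\ \pm\ \psi\big(T(\tau-\lambda)\big)\ \pm\ \psi\big(T(\tau+\lambda)\big).\]
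The integral differs from the indicator function $\mathbf 1_{[-\lambda,\lambda]}$ by at most $\Phi(T(\tau-\lambda))+\Phi(T(\tau+\lambda))$. Hence $f_-\leq\mathbf 1_{[-\lambda,\lambda]}\leq f_+$, and
\begin{equation}\label{approx}
|f_\pm(\tau)-\mathbf 1_{[0,\lambda]}(\tau)|\leq C\,(1+T|\tau-\lambda|)^{-n-1}\qquad(\tau\geq0).
\end{equation}
In particular $\Nc(\lambda)$ lies between the traces of $f_-(\sqrt\Delta)$ and $f_+(\sqrt\Delta)$ on $M$.

Let $f$ be either function, and let $k=k_f$ be the kernel (\ref{kernel}). The Fourier transform of $f$ is supported in $[-T,T]$. By the finite propagation speed of the wave equation, $k(r)=0$ for $r>T$. On $M$ we have
\begin{equation}\label{trace}
\tr f(\sqrt\Delta)=Vk(0)+\int_M\sum_{\gamma\neq e}k\big(d(x,\gamma x)\big)\,dx .
\end{equation}
Since $\tau\leq\lambda(1+T|\tau-\lambda|)$, the bounds (\ref{planch}) and (\ref{approx}) give
\[|k(0)-m(\lambda)|\leq C\lambda^{n-1}/T .\]

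For $\tau\leq\lambda$ we have $(1+\tau r)^{-3/2}\leq(\lambda/\tau)^{3/2}(1+\lambda r)^{-3/2}$. For $\tau\geq\lambda$ the same holds without the factor $(\lambda/\tau)^{3/2}$. So Lemma~\ref{spherical}, with (\ref{planch}) and (\ref{approx}), gives
\[|k(r)|\leq Ce^{CT}\lambda^n(1+\lambda r)^{-3/2}\qquad(0\leq r\leq T).\]
Split the values of $\lambda\,d(x,\gamma x)$ into dyadic ranges. The last term of (\ref{trace}) is then bounded in absolute value by
\[Ce^{CT}\lambda^n\Big(\sum_{j\geq0,\ 2^j\leq\lambda}2^{-3j/2}P(2^j/\lambda)+\lambda^{-3/2}P(T)\Big).\]
By Proposition~\ref{scaling}, $P(2^j/\lambda)\leq C2^{j\kappa}\lambda^{-\kappa}P(T)$. Since $\kappa<3/2$, the whole expression is at most $Ce^{CT}\lambda^{n-\kappa}P(T)$. Theorem~\ref{moment} completes the proof.
\end{proof}

In the following corollaries, $X$ is as in Theorem~\ref{MainThm}.

\subsection*{Weyl's Law}

\begin{cor}\label{Weyl}
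There is a constant $C$, depending only on $X$, such that every compact orbifold $\Gamma\backslash X$ satisfies
\[|\Nc(\lambda)-c_nV\lambda^n|\leq CV\lambda^{n-1}\qquad(\lambda\geq1).\]
If $\Gamma$ contains no reflections, then for $\lambda\geq2$ the right side may be replaced by $CV\lambda^{n-1}/\log\lambda$.
\end{cor}

\begin{proof}
Use (ii) with $\omega\leq1$, together with (\ref{planch}). For the first bound take $T=1$. For the second take $T=\max(1,c\log\lambda)$, with $c>0$ so small that $e^{CT}=O(\lambda^{1/8})$.
\end{proof}

The second bound applies to all manifolds, to all orientable orbifolds, and to all quotients of the complex, quaternionic and octonionic hyperbolic spaces.

\subsection*{Limit Multiplicities}

\begin{cor}\label{equiv}
For a sequence of cocompact lattices $\Gamma_i$ of $G$, the following are equivalent.
\begin{enumerate}[(a)]
\item The sequence is Benjamini--Schramm convergent.
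\item The sequence is Plancherel convergent.
\item $\displaystyle\sup_{\lambda\geq1}\ \lambda^{1-n}\,|\Nc_i(\lambda)/V_i-m(\lambda)|\to0$.
\end{enumerate}
\end{cor}

\begin{proof}
Assume (a). Then (i) gives (b). By (ii), the upper limit of the supremum in (c) is at most $C/T$ for every $T$, which gives (c).

Assume (b). Choose $f\geq0$ with $f\geq1$ on $\{g:d(x_0,gx_0)\leq R\}$. Then $\omega_i(R)\leq V_i^{-1}\tr\pi_{\Gamma_i}(f)-f(e)$, and (a) follows.

Assume (c), and let $p(r)>0$ be the heat kernel of $X$ at time $1$. Since $m(1)=0$, the convergence of $\Nc_i/V_i$ to $m$ is also uniform on $[0,1]$. Integration by parts gives $V_i^{-1}\tr e^{-\Delta}\to p(0)$. By (\ref{trace}), which also holds for the heat kernel, the difference between the two sides is at least $\omega_i(R)\min_{[0,R]}p$. This gives (a).
\end{proof}

\begin{cor}
For each irreducible unitary representation $\pi$ of $G$ there is a constant $C_\pi$ such that, for every cocompact lattice $\Gamma$, the multiplicity of $\pi$ in $L^2(\Gamma\backslash G)$ is at most $C_\pi V$.
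\end{cor}

\begin{proof}
Apply (i) to $f=u*u^*$, where $u\in C_c^\infty(G)$ and $\pi(u)\neq0$. Every irreducible summand contributes a non-negative amount to the trace, and each copy of $\pi$ contributes the same positive amount.
\end{proof}

The limit need not be $X$ itself. Let $\mu_\Gamma$ be the distribution of $g^{-1}\Gamma g$, for $g$ chosen at random in $\Gamma\backslash G$. This is a probability measure on the compact Chabauty space of closed subgroups of $G$.

\begin{cor}
If $\mu_{\Gamma_i}\to\mu$ weakly, then $\mu$-almost every subgroup is discrete, and for all $f\in C_c^\infty(G)$,
\[\frac1{V_i}\tr\pi_{\Gamma_i}(f)\longrightarrow\int\sum_{\gamma\in\Lambda}f(\gamma)\,d\mu(\Lambda).\]
\end{cor}

\begin{proof}
Let $U$ be a relatively compact open set containing $e$ and the support of $f$. The function $\Lambda\mapsto\#(\Lambda\cap U)$ is lower semicontinuous, and is infinite when $\Lambda$ is not discrete. By Theorem~\ref{moment}, its $s$th moments under the $\mu_{\Gamma_i}$ are bounded. This gives the first claim, and shows that the sums $\sum_{\gamma\in\Lambda}f(\gamma)$ are uniformly integrable.

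Because $G$ has no small subgroups, the subgroups near a discrete one all meet a fixed neighborhood of $e$ trivially. So the sum is continuous at every discrete $\Lambda$, and the integrals converge.
\end{proof}

\subsection*{Betti Numbers}

Let $b_k^{(2)}$ be the value on the diagonal of the trace of the projection onto the $L^2$ harmonic $k$-forms of $X$. It vanishes unless $k=n/2$ \cite{Bor}.

\begin{cor}\label{betti}
If the cocompact lattices $\Gamma_i$ are Benjamini--Schramm convergent, then for every $k$,
\[\dim H^k(\Gamma_i;\mathbb R)/V_i\to b_k^{(2)}.\]
\end{cor}

\begin{proof}
Write $b_k=\dim H^k(\Gamma_i;\mathbb R)$, which is the dimension of the kernel of the Laplacian $\Delta_k$ on $k$-forms. Let $f\geq0$ be an even Schwartz function with $f(0)=1$ and with Fourier transform supported in $[-1,1]$. On $X$, the operator $f(T\sqrt{\Delta_k})$ has a smooth invariant kernel supported within distance $T$ of the diagonal. Let $t_k(T)$ be its trace on the diagonal.

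Since $P_i(T)/V_i\to0$, the trace of this operator on $\Gamma_i\backslash X$, divided by $V_i$, tends to $t_k(T)$. By dominated convergence, $t_k(T)\to b_k^{(2)}$ as $T\to\infty$. The trace is at least $b_k$, so $\limsup b_k/V_i\leq b_k^{(2)}$. This settles the case $k\neq n/2$.

The non-zero eigenvalues cancel in the alternating sum of the traces, which therefore equals $\sum(-1)^kb_k$. It follows that $\sum(-1)^kb_k/V_i\to\sum(-1)^kb_k^{(2)}$. This settles the middle degree.
\end{proof}

\subsection*{Dimensions Two and Three}

The equality $\sigma=h$ in these dimensions reflects a real failure. Let $Y$ be an orientable cusped hyperbolic manifold of finite volume and dimension $n=2$ or $3$. If $n=3$, then $Y$ is approximated, geometrically and in volume, by its closed Dehn fillings. If $n=2$, the same is true of two copies of $Y$: open the cusps into short boundary geodesics and double.

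The essential spectrum of $Y$ begins at $(n-1)^2/4$. So for $\lambda>(n-1)/2$, the approximating closed manifolds have $\Nc(\lambda)\to\infty$ while their volumes stay bounded \cite{JZ,CD}. Thus Corollary~\ref{Weyl} fails.

At depth $t$ in a cusp, the volume density is comparable to $e^{-(n-1)t}$ and $N_1$ is comparable to $e^{(n-1)t}$. Hence $\int_YN_1=\infty$, and by Fatou's lemma $P(1)/V\to\infty$ along the approximating manifolds. Now let $Y$ run through a tower of normal covers with trivial intersection, and replace each cover by a sufficiently close closed approximation. The resulting sequence is Benjamini--Schramm convergent, but $P_i(1)/V_i\geq1$, so it is not Plancherel convergent. For surfaces, the failure of the implication is due to Gavelli and Kamp \cite{GK}.

\section{History}\label{history}

Earlier results on the spectrum of a varying compact quotient mostly assume that the lattices are uniformly discrete, arithmetic, or torsion free. We describe those closest to Theorem~\ref{MainThm}.

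\subsection*{Eigenvalue Counts}
For a fixed closed manifold, the remainder $O(\lambda^{n-1})$ in Weyl's law is due to Avakumovi\'c and Levitan, and in greater generality to H\"ormander \cite{Hor}. B\'erard \cite{Ber} gained a logarithm in non-positive curvature. The smoothing argument in Section~\ref{Sec:Spec} is the classical one; what is new is the bound, uniform in $\Gamma$, for the terms with $\gamma\neq e$.

Buser, Colbois and Dodziuk \cite{BCD} studied Margulis tubes in manifolds of pinched negative curvature. They bounded the number of eigenvalues below $(n-1)^2/4$ by a multiple of the volume. The accumulation of eigenvalues above this threshold in dimensions two and three was measured by Ji and Zworski \cite{JZ} and by Chavel and Dodziuk \cite{CD}.

\subsection*{Limit Multiplicities}
The subject begins with the work of DeGeorge and Wallach \cite{DW} on towers of normal subgroups, which was completed by Delorme \cite{Del}. The theorem for uniformly discrete sequences is in \cite{7s}. Deitmar \cite{Dei} extended it to locally compact groups, and we follow his definition of Plancherel convergence.

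The closest precursor of Theorem~\ref{moment} is also in \cite{7s}. For real hyperbolic \emph{manifolds} of dimension at least four, the authors estimate the heat kernel on Margulis tubes, using the rank of a torus that contains the tube group. For such manifolds a bound on the first moment of $N_R$ is implicit in their work. That argument rests on the thin part being a disjoint union of tubes about closed geodesics, which is not the case for orbifolds.

For arithmetic lattices, Fr\k{a}czyk \cite{Fra} proved limit multiplicity without uniform discreteness for torsion free congruence lattices in dimensions two and three. Fr\k{a}czyk, Hurtado and Raimbault \cite{FHR1,FHR2} bounded the thin parts of arithmetic quotients of general symmetric spaces. Their methods reach higher rank, but do not apply to non-arithmetic lattices.

\subsection*{Thin Parts}
Kazhdan and Margulis \cite{KM} showed that every quotient has a thick point, Wang \cite{Wang69} estimated its radius, and \cite{AW,AWW} estimated the resulting volume. Gelander, Levit and Margulis \cite{GLM} proved a contraction inequality for a small negative power of the discreteness radius, and deduced that the thin part has polynomially small volume. Proposition~\ref{contract} is an inequality of the same type. It differs in counting all the short elements, with an exponent larger than $1$, and this is what the trace formula requires.

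\subsection*{Betti Numbers}
For manifolds, Corollary~\ref{betti} is due to \cite{7s} in the real hyperbolic case, and to Ab\'ert, Bergeron, Biringer and Gelander \cite{ABBG} in general. For orbifolds, upper bounds linear in the volume were proved by Samet \cite{Sam} with rational coefficients. Kapon and Slutsky \cite{KS} extended them to arbitrary fields in negative curvature.

\end{document}
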